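\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Alt}{\operatorname{Alt}}

\begin{document}
\title[On Kamowitz's vanishing theorem]{On Kamowitz's vanishing theorem for commutative C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer an old question about the continuous Hochschild cohomology of commutative C$^*$-algebras. Kamowitz proved in 1962 that $C(K)$ has no cohomology in degrees $1$ and $2$ with coefficients in a symmetric Banach module. We show that this fails in every higher degree, even when the module is the algebra itself: there is a compact Hausdorff space $K$ with $\HH^n(C(K),C(K))\neq 0$ for all $n\geq 3$. The cocycles may be taken completely bounded. For metrizable $K$ the answer depends on the category of modules. Symmetric operator modules then have no cohomology in positive degrees. On the other hand, for any fixed $n\geq 3$, the $n$th cohomology vanishes for all symmetric Banach modules if and only if some derived set of $K$ of finite order is empty. So Kamowitz's theorem cannot be extended for $C[0,1]$ either. The proofs start from primitives with values in the second dual, and show that a certain part of such a primitive has more continuity than its norm allows.
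\end{abstract}

\maketitle

\section{Notation, background and the main theorem}

The cohomology theory of Banach algebras began in 1962 with a paper of H.~Kamowitz \cite{Ka} (see \cite{He1,He2,SS} for accounts of the subject). He proved that if $K$ is a compact Hausdorff space, and $X$ is a Banach $C(K)$-bimodule on which the left and right actions agree, then
$$\HH^1(C(K),X)=\HH^2(C(K),X)=0 .$$
B.~E.~Johnson extended this to all commutative amenable Banach algebras \cite{J1}. If $X$ is a dual module then the groups vanish in all positive degrees \cite{J1,KR}. To the best of our knowledge it has remained open since that time whether Kamowitz's theorem holds in degrees $n\geq 3$, even for $X=C(K)$. This last case is the one which occurs in perturbation theory, where the standard criterion for stability of the product of a Banach algebra $\A$ is $\HH^2(\A,\A)=\HH^3(\A,\A)=0$ \cite{J2,RT}.

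Our main result is that the answer is negative in each degree $n\geq 3$, already for $X=C(K)$. We also determine the metrizable spaces for which the theorem does extend.

The proof resembles in one respect that of D.~P.~Blecher's Morita theorem for C$^*$-algebras \cite{B}. There an abstract hypothesis first yields elements of the enveloping von Neumann algebra. These are read as semicontinuous functions on a weak* compact set of functionals, and are then shown to be continuous. Here amenability yields primitives with values in a second dual, and their alternating parts descend to the original module. We evaluate these parts at lower semicontinuous projections in the enveloping von Neumann algebra, and obtain a function on a weak* compact set of cochains. This function retains enough continuity for its values to be computed, and they are incompatible with the norm of the primitive. Another theme of \cite{B}, the difference between operator modules and Banach modules, turns out to decide the metrizable case.

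We now fix notation. Throughout, $K$ is a compact Hausdorff space and $\A=C(K)$. The letters $X,Y$ denote unital Banach $\A$-bimodules with contractive actions. An $n$-\emph{cochain} is a bounded $n$-linear map $f:\A^n\to X$. Its coboundary is
\begin{align*}
\delta f(a_1,\dots,a_{n+1})={}&a_1f(a_2,\dots,a_{n+1})+\sum_{i=1}^n(-1)^if(a_1,\dots,a_ia_{i+1},\dots,a_{n+1})\\
&+(-1)^{n+1}f(a_1,\dots,a_n)a_{n+1}.
\end{align*}
We call $f$ a \emph{cocycle} if $\delta f=0$, and we call $g$ a \emph{primitive} of $f$ if $\delta g=f$. The space $\HH^n(\A,X)$ consists of the $n$-cocycles modulo those which have a primitive. Complete boundedness of multilinear maps is meant in the sense of \cite{CES}, that is, with respect to the Haagerup tensor product. We put
$$\Alt f(a_1,\dots,a_n)=\sum_{\nu\in S_n}\operatorname{sgn}(\nu)\,f(a_{\nu(1)},\dots,a_{\nu(n)}).$$

For $t\in K$, let $\C_t$ be $\C$ with $a$ acting on both sides as $a(t)$. Cochains with values in $\C_t$ are multilinear forms, and sets of them will always carry the topology of pointwise convergence. If $\chi(a)=a(x)-a(t)$ for some $x\in K$, then $\delta\chi=-\chi\otimes\chi$. For functionals $\chi_1,\dots,\chi_k$ of this kind the Leibniz rule therefore gives
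\begin{equation}\label{leib}
\delta(\chi_1\otimes\cdots\otimes\chi_k)=\sum_{i=1}^k(-1)^i\,\chi_1\otimes\cdots\otimes\chi_i\otimes\chi_i\otimes\cdots\otimes\chi_k .
\end{equation}

Put $K^{(0)}=K$, and let $K^{(m+1)}$ be the set of nonisolated points of $K^{(m)}$. We say that $K$ has \emph{finite height} if $K^{(m)}=\emptyset$ for some finite $m$, and \emph{infinite height} otherwise. The space $K$ is \emph{scattered} if each nonempty closed subset has an isolated point. Finite products and continuous Hausdorff images of scattered compact spaces are scattered, and $C(K)^*=\ell^1(K)$ for such spaces \cite{Se}. Intervals of ordinals carry the order topology, and $\omega_i$ is the first ordinal of cardinality $\aleph_i$. The symbol $\E$ always denotes a finite average.

\begin{definition}
A bimodule $X$ is a \emph{symmetric Banach module} if $ax=xa$ for all $a\in\A$ and $x\in X$. It is a \emph{symmetric operator module} if there is a unital $*$-representation $\pi$ of $\A$ such that $X$ is a closed subspace of $\pi(\A)'$ with $\pi(\A)X\subset X$, the actions being given by $\pi$.
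\end{definition}

In particular $\A$ is a symmetric operator module over itself. Parts (1) and (2) of the following theorem are proved in \S\S2 and 3. Part (3) is the easy one, and is proved in Remark 1.

\begin{theorem}\label{main}
{\rm (1)} There is a scattered compact Hausdorff space $K$ such that
$$\HH^n(C(K),C(K))\neq 0\qquad\text{for every } n\geq 3 .$$
In each of these degrees there is a completely bounded cocycle with no bounded primitive.

{\rm (2)} If $K$ is any compact Hausdorff space of infinite height, for example $[0,1]$, and $n\geq 3$, then $\HH^n(C(K),X)\neq0$ for some symmetric Banach module $X$.

{\rm (3)} If $K$ is metrizable, then $\HH^n(C(K),X)=0$ for every $n\geq1$ and every symmetric operator module $X$.
\end{theorem}

\medskip
\noindent{\bf Remark 1).} Part (3) is a parametrized form of Helemskii's construction showing that the maximal ideals of $\A$ are projective \cite{He1}. We claim no novelty for the case $X=\A$ (compare \cite{J2,PR}), and give the argument to show where the boundary lies.

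By Kamowitz's theorem we may suppose that $n\geq3$. Let $f$ be an $n$-cocycle. By the usual normalization we may assume that $f$ vanishes whenever one of its arguments is $1$. Let $d\leq1$ be a metric for $K$, put $d_t=d(t,\cdot)$, and let $I_t$ be the ideal of functions vanishing at $t$. Choose continuous $\phi_m,\psi_m:[0,1]\to[0,1]$, for $m\geq0$, such that $\sum_m\phi_m=1$ on $(0,1]$, $\psi_m\phi_m=\phi_m$, and $\psi_m=0$ outside $(2^{-m-1},2^{-m+1})$. Set
$$\rho_t(a)=\sum_m\psi_m(d_t)\otimes\phi_m(d_t)\,(a-a(t)).$$
A finite sum of these terms, with indices $m\geq m_0$ all of one parity, is the average over signs $\epsilon_m$ of
$$\Big(\sum\epsilon_m\psi_m(d_t)\Big)\otimes\Big(\sum\epsilon_m\phi_m(d_t)(a-a(t))\Big).$$
So its projective tensor norm is at most $\sup\{|a(x)-a(t)|:d(t,x)\leq2^{1-m_0}\}$. Thus the series converges uniformly in $t$, its sum is norm continuous in $t$, and $\|\rho_t(a)\|\leq4\|a\|$. All the factors lie in $I_t$. For $a,b\in I_t$ we have $\rho_t(ab)=\rho_t(a)b$, and multiplication sends $\rho_t(a)$ to $a$.

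The product $*$-homomorphism $C(K)\otimes_{min}\pi(\A)'\to\pi(\A)'$ restricts to a contraction $\mu:C(K,X)\to X$. Define a cochain by
$$g(a_1,\dots,a_{n-1})=-\mu\big(t\mapsto f(\rho_t(a_1),a_2,\dots,a_{n-1})\big),$$
where $\rho_t(a_1)$ fills the first two places of $f$. In the quotient $X_t=X/\overline{I_tX}$, the elements $\mu(\Phi)$ and $\Phi(t)$ have the same image. Hence the identity $\delta f=0$, applied to $\rho_t(a_1)\otimes a_2\otimes\cdots\otimes a_n$ with all $a_i\in I_t$, says that $(f-\delta g)(a_1,\dots,a_n)$ is zero in $X_t$. Since $f-\delta g$ vanishes when an argument is $1$, each of its values $x$ is zero in every $X_t$.

Given $\eta>0$, there is then for each $t$ some $u_t\in\A$, equal to $1$ near $t$, with $\|u_tx\|<\eta$. By compactness there are a finite partition of unity $(v_j)$ and points $t_j$ with $v_ju_{t_j}=v_j$. So $x=\mu(\sum_jv_j\otimes u_{t_j}x)$ has norm at most $\eta$. Therefore $f=\delta g$.

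\medskip
\noindent{\bf Remark 2).} Neither hypothesis in (3) can be dropped, by (1) and (2). The space in (1) is constructed in ZFC and has cardinality $\aleph_\omega$. If only the degree $3$ is wanted, the construction gives a space of cardinality $\aleph_1$. This is the least possible, since countable compact spaces are metrizable. Part (1) also shows that the completely bounded cohomology $\HH^n_{cb}(C(K),C(K))$ can be nonzero for all $n\geq3$. The module in (2) is separable when $K$ is metrizable.

\medskip
\noindent{\bf Remark 3).} If $K$ is metrizable and of finite height, then $C(K)$ has bidimension at most $2$; that is, $\HH^n(C(K),X)=0$ for $n\geq3$ and all Banach bimodules $X$ (see \cite{T}). Together with (2), this shows that for metrizable $K$ and any fixed $n\geq3$, Kamowitz's theorem holds in degree $n$ if and only if $K$ has finite height.

\medskip
\noindent{\bf Remark 4).} The closest earlier nonvanishing results that we know concern modules which are not symmetric. Helemskii's global dimension theorem gives a bimodule with $\HH^2(C(K),X)\neq0$ whenever $K$ is infinite \cite{He1}, and Moran obtained cohomology in arbitrarily high degrees for certain large spaces \cite{Mo}. The coefficients there are spaces of operators between two left modules, and the two actions are different. Kamowitz's theorem shows, in degree $2$, that such classes need have no symmetric counterpart.

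\section{Preliminary lemmas}

Our first lemma brings a part of each primitive down from the second dual. The use of $X^{**}/X$ in its proof goes back to Johnson's treatment of degree $2$ in \cite{J1}.

\begin{lemma}\label{desc}
Let $k\geq1$. To each $(k+1)$-cocycle $f$ with values in a symmetric Banach module $X$ one can assign a $k$-cochain $f^\flat$ with values in $X$, in such a way that
\begin{enumerate}
\item[(a)] $\|f^\flat\|\leq k!\,\|f\|$;
\item[(b)] $(\delta s)^\flat=\Alt s$ for each $k$-cochain $s$;
\item[(c)] $(T\circ f)^\flat=T\circ f^\flat$ for each bounded module map $T:X\to Y$ between symmetric Banach modules.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be a cocycle of any degree $p+1\geq1$. Define $s(a_1,\dots,a_p)\in X^{**}$ to be the weak* average of $u^*f(u,a_1,\dots,a_p)$ with respect to an invariant mean on the unitary group of $\A$. Then $\|s\|\leq\|f\|$. The average of $u^*f(ua_1,a_2,\dots,a_{p+1})$ is $a_1s(a_2,\dots,a_{p+1})$, by invariance if $a_1$ is unitary, and by linearity in general. So averaging the identity $u^*\delta f(u,a_1,\dots,a_{p+1})=0$ gives $f=\delta s$.

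Next, $\Alt\circ\,\delta=0$ for symmetric modules. Indeed each middle term of a coboundary is symmetric in two of the variables, while the two outer terms cancel after a cyclic permutation. Since $X^{**}$ is symmetric, the first paragraph now shows that $\Alt$ annihilates every cocycle of positive degree with values in a symmetric module.

Now take $p=k$, and put $f^\flat=\Alt s$. Two primitives of $f$ with values in $X^{**}$ differ by a cocycle, so any of them gives the same $f^\flat$. The image of $s$ in the symmetric module $X^{**}/X$ is a cocycle, so $f^\flat$ has values in $X$. Now (a) and (b) are clear, and (c) holds because $T^{**}\circ s$ is a primitive of $T\circ f$.
\end{proof}

The next three lemmas are needed for part (1). The first two are well known in substance.

\begin{lemma}\label{tail}
Let $\Gamma$ be a finite product of intervals $[0,\omega_i)$, with $1\leq i<\infty$ and repetitions allowed, ordered coordinatewise. Let $\Phi$ be a map from $\Gamma$ to a Banach space which takes increasing sequences to convergent sequences. Then $\Phi$ is constant on $\{\gamma:\gamma\geq\gamma^0\}$ for some $\gamma^0\in\Gamma$.
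\end{lemma}

\begin{proof}
For each $m\geq1$ there is $\gamma^m$ such that $\|\Phi(\gamma)-\Phi(\gamma^m)\|\leq1/m$ for all $\gamma\geq\gamma^m$. Otherwise we could build an increasing sequence whose image is not Cauchy. Let $\gamma^0\in\Gamma$ be an upper bound of the $\gamma^m$.
\end{proof}

Increasing sequences converge in $\Gamma$, so the lemma applies to every sequentially continuous $\Phi$.

\begin{lemma}\label{schur}
Let $Z$ be compact and scattered, and let $\phi$ be a bounded $k$-linear form on $C(Z)$. If $(a_m)$ is weakly Cauchy in $C(Z)$, then the $(k-1)$-linear forms obtained by inserting $a_m$ in any one fixed place of $\phi$ converge in norm.
\end{lemma}

\begin{proof}
Passing to differences, it suffices to show that $\|\phi(a_m,\cdot,\dots,\cdot)\|\to0$ when $(a_m)$ is weakly null. This is clear for $k=1$. Let $k\geq2$, and take bounded sequences $(b^2_m),\dots,(b^{k-1}_m)$. Pairing the last place of $\phi$ with an element of $C(Z)^{**}$ gives a bounded $(k-1)$-linear form. By induction, then, the functionals $\phi(a_m,b^2_m,\dots,b^{k-1}_m,\cdot)$ are weakly null in $\ell^1(Z)$. By Schur's theorem they are norm null.
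\end{proof}

We shall twice use Hilbert's inequality, in the following form: a square matrix with entries $1/(p-q)$ off the diagonal, and $0$ on it, has operator norm less than $4$.

\begin{lemma}\label{hilb}
For each $N\geq2$ there are a number $\varepsilon$ with $(\log N)/N\leq\varepsilon\leq1$, and a real $N\times N$ matrix $[c_{pq}]$, such that for $0\leq m\leq N$
$$\sum_{p,q\leq m}c_{pq}=\begin{cases}\varepsilon&\text{if $m$ is odd,}\\ 0&\text{if $m$ is even,}\end{cases}$$
and such that $\|\sum_{p,q}c_{pq}u_pv_q\|\leq5$ for all Hilbert space contractions $u_p,v_q$.
\end{lemma}

\begin{proof}
Let $d$ run over the odd positive integers, and put
$$\varepsilon=\frac2N\sum_{d<N}\frac1d,\qquad c_{pq}=\frac{(-1)^{p+1}}{N(p-q)}\ \ (p\neq q),\qquad c_{pp}=(-1)^{p+1}\frac2N\sum_{p\leq d<N}\frac1d .$$
The bounds on $\varepsilon$ are immediate. We have
$$\sum_{q<p}(c_{pq}+c_{qp})=(-1)^{p+1}\frac2N\sum_{d<p}\frac1d .$$
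Adding $c_{pp}$ gives $(-1)^{p+1}\varepsilon$, which proves the first assertion. The row $[\pm u_p]$ and the column $[v_q]$ have norm at most $\sqrt N$. So by Hilbert's inequality the terms with $p\neq q$ contribute at most $4$ to the norm. Finally $\sum_p|c_{pp}|=\frac2N\sum_{d<N}1\leq1$.
\end{proof}

The rest of this section prepares for part (2). Let $V_p(K)$ be the image in $C(K^{p+1})$ of the projective tensor product of $p+1$ copies of $C(K)$, with the quotient norm. We write its elements as $F(t;x_1,\dots,x_p)$. It is a symmetric Banach module under multiplication in the variable $t$. Let $W_p(K)$ be the closed submodule of those $F$ which vanish whenever some $x_i$ equals $t$. For $1\leq i\leq p$ there is a contractive module map $\Delta_i:V_{p+1}(K)\to V_p(K)$, given by
$$\Delta_iF(t;x_1,\dots,x_p)=F(t;x_1,\dots,x_i,x_i,\dots,x_p).$$

Let $\Omega=\{-1,1\}^J$, with its uniform probability measure. Write $r_1,\dots,r_J$ for the coordinate functions, and $P_l$ for the conditional expectation onto the functions of the first $l$ coordinates. Given distinct $j_1,\dots,j_M$, there are functions $a_\epsilon\in C(\Omega)$, for $\epsilon\in\{-1,1\}^M$, with
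\begin{equation}\label{riesz}
\|a_\epsilon\|_\infty\leq2\sqrt M\qquad\text{and}\qquad\E_\epsilon\,\epsilon_ua_\epsilon=r_{j_u}\quad(1\leq u\leq M).
\end{equation}
Indeed the Riesz product $a_\epsilon=z^{-1}\prod_u(1+z\epsilon_ur_{j_u})$ will do, where $z^2=-1/M$. For $m<j$ define a functional on $V_1(\Omega)$ by
$$\theta_{m,j}(a_0\otimes a_1)=\int a_0\,P_m(r_ja_1).$$

Suppose that $J$ is a multiple of $N^N$, where $N\geq2$. Divide $\{1,\dots,J\}$ into consecutive \emph{blocks} of length $N^N$. To the block $B=\{l_*+1,\dots,l_*+N^N\}$ we attach a \emph{random triple} $(m,l,j)$ as follows. Choose $s,d_0,\dots,d_{N-1}$ independently and uniformly from $\{0,\dots,N-1\}$, and put
$$l_u=l_*+\sum_{v\geq u}d_vN^v\quad(0\leq u\leq N),\qquad m=l_{s+1},\quad l=l_s,\quad j=l_0+1 .$$
Thus $m\leq l<j$, and $j\in B$.

\begin{lemma}\label{block}
Let $\rho:C(\Omega)\to W_2(\Omega)$ be linear. Suppose that for each $j$ in the block $B$, the function $\rho(r_j)$ depends only on the first $j$ coordinates of each of its three variables. Then, averaging over the random triple of $B$,
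$$\E\,|\theta_{m,j}(\Delta_1\rho(r_j))|\leq10\,\|\rho\|/\sqrt N .$$
\end{lemma}

\begin{proof}
Number the three variables $0,1,2$. Put $F_j=\rho(r_j)$, and for $p=1,2$ let $F_j^p$ be $F_j$ multiplied by $r_j$ in the variable $p$. These functions have norm at most $\|\rho\|$. Given $(m,l,j)$, put $Q=P_j-P_l$. We define functionals on $V_2(\Omega)$ by their values at $a_0\otimes a_1\otimes a_2$:
\begin{align*}
T&=\int P_la_0\cdot P_la_1\cdot P_la_2, &U_0&=\int P_ma_0\cdot Qa_1\cdot Qa_2\cdot r_j,\\
U_1&=\int Qa_0\cdot P_m(r_ja_1)\cdot Qa_2, &U_2&=\int Qa_0\cdot Qa_1\cdot P_m(r_ja_2).
\end{align*}
For $q=0,1,2$, let $T_q$ be defined as $T$ is, but with $P_ma_q$ in place of $P_la_q$.

By hypothesis $F_j$ is a sum of elementary tensors whose factors satisfy $Qa=a-P_la$. Expanding, and using $P_lr_j=0$, we get
$$U_0(F_j)=\theta_{m,j}(\Delta_1F_j)-T_0(F_j^1)-T_0(F_j^2).$$
Similarly, since $F_j(t;x,t)=F_j(t;t,x)=0$, we get $U_p(F_j)=-T_p(F_j^p)$ for $p=1,2$. Hence
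\begin{equation}\label{split}
\theta_{m,j}(\Delta_1F_j)=(U_0-U_1-U_2)(F_j)+\sum_{p=1,2}(T_0-T_p)(F^p_j).
\end{equation}

First fix $q$, $s$, and all the digits other than $d_s$. As $d_s$ varies we obtain $N$ triples, whose intervals $(l,j]$ are disjoint. Label them by $u$, and write $j_u$, $Q^u$, $U^u_q$ for the corresponding objects. The projections $Q^u$ are mutually orthogonal. So by the Cauchy--Schwarz inequality $\|\sum_uz_uU^u_q\|\leq1$ whenever all $|z_u|=1$. For suitable such $z_u$, \eqref{riesz} gives
$$\sum_u|U^u_q(F_{j_u})|=\E_\epsilon\Big(\sum_uz_u\epsilon_uU^u_q\Big)(\rho(a_\epsilon))\leq2\sqrt N\,\|\rho\| .$$
Thus $\E|U_q(F_j)|\leq2\|\rho\|/\sqrt N$.

Next fix all the digits, and hence $j$, and let $s$ vary. By orthogonality,
$$\sum_s\|(P_{l_s}-P_{l_{s+1}})a\|_2\leq\sqrt N\,\|a\|_\infty .$$
So $\sum_s|(T-T_q)(F)|\leq\sqrt N\,\|F\|$ for every $F\in V_2(\Omega)$, as one checks on elementary tensors. Thus $\E|(T-T_q)(F_j^p)|\leq\|\rho\|/\sqrt N$. Inserting three estimates of the first kind and four of the second in \eqref{split} proves the lemma.
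\end{proof}

\section{Completion of the proof}

Throughout this section $n\geq3$ and $k=n-2$. We begin with part (1). Let
$$Z=\prod_{i=1}^k[0,\omega_i],\qquad\Gamma=\prod_{i=1}^k[0,\omega_i),\qquad o=(\omega_1,\dots,\omega_k).$$
Then $Z$ is compact and scattered, and the coordinatewise minimum $x\wedge y$ is jointly continuous. By a \emph{scalar cochain} we mean a cochain on $C(Z)$ with values in $\C_o$. If $L$ is a set of scalar $n$-cocycles, a \emph{section} over $L$ is a continuous map $S$ from $L$ to the scalar $(n-1)$-cochains such that $\delta S(f)=f$. We put $\|S\|=\sup_{f\in L}\|S(f)\|$.

\begin{proposition}\label{reduce}
Suppose that for each $n\geq3$ there are scattered compact sets $L_1,L_2,\dots$ of scalar $n$-cocycles, with a common bound on their completely bounded norms, such that every section over $L_m$ satisfies $\|S\|\geq m^2$. Then part {\rm (1)} of Theorem \ref{main} holds.
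\end{proposition}

\begin{proof}
Let $K_{n,m}=Z\times L_m$. Let $K$ be the one point compactification of the disjoint union of all the $K_{n,m}$; it is scattered. Fix $n$. For $a\in C(K)$ and $(y,f)\in K_{n,m}$, define $a^{y,f}\in C(Z)$ by $a^{y,f}(x)=a(x\wedge y,f)$. This function depends norm continuously on $(y,f)$. The map $a\mapsto a^{y,f}$ is a $*$-homomorphism, and $a^{y,f}(o)=a(y,f)$. Put
$$F(a_1,\dots,a_n)(y,f)=\tfrac1m\,f(a_1^{y,f},\dots,a_n^{y,f})\qquad\text{for }(y,f)\in K_{n,m},\ m\geq1,$$
and let $F(a_1,\dots,a_n)$ be zero on the rest of $K$. The facts just listed show that $F$ is a cocycle with values in $C(K)$. It is completely bounded, since matrix norms over $C(K)$ are computed pointwise.

Suppose that $F=\delta G$ with $G$ bounded. Fix $m$. For $b\in C(Z)$, let $\tilde b\in C(K)$ be $b(y)$ at $(y,f)\in K_{n,m}$, and zero elsewhere. The map $b\mapsto\tilde b$ is multiplicative, and $\tilde b^{\,o,f}=b$. So
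$$S(f)(b_1,\dots,b_{n-1})=m\,G(\tilde b_1,\dots,\tilde b_{n-1})(o,f)$$
defines a section over $L_m$. Hence $m\|G\|\geq m^2$ for every $m$, which is impossible.
\end{proof}

It remains to construct such sets of cocycles. Write $o[i,\alpha]$ for the point obtained from $o$ by changing the $i$th coordinate to $\alpha$, and put
$$\chi^i_\alpha(a)=a(o[i,\alpha])-a(o)\qquad(\alpha\leq\omega_i).$$
These functionals depend continuously on $\alpha$, and $\chi^i_{\omega_i}=0$. For $\gamma<\omega_i$, let $e^i_\gamma\in C(Z)$ be the characteristic function of $\{x:x_i\leq\gamma\}$. Then $\chi^i_\alpha(e^j_\gamma)$ is $1$ if $i=j$ and $\alpha\leq\gamma$, and is $0$ otherwise.

Fix $N\geq2$, and take $\varepsilon$ and $[c_{pq}]$ from Lemma \ref{hilb}. For $\beta\in Z$ and $0\leq i\leq k$ define scalar $(k+1)$-cochains
$$g_i(\beta)=\varepsilon\sum_{j=1}^i(-1)^j\,\chi^1_{\beta_1}\otimes\cdots\otimes\chi^j_{\beta_j}\otimes\chi^j_{\beta_j}\otimes\cdots\otimes\chi^k_{\beta_k}.$$
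By \eqref{leib},
\begin{equation}\label{ends}
g_0(\beta)=0,\qquad g_k(\beta)=\varepsilon\,\delta(\chi^1_{\beta_1}\otimes\cdots\otimes\chi^k_{\beta_k}).
\end{equation}
For $1\leq i\leq k$ and $\alpha\in[0,\omega_i]^N$, put
$$g_i(\beta;\alpha)=g_{i-1}(\beta)+(-1)^i\,\chi^1_{\beta_1}\otimes\cdots\otimes\Big(\sum_{p,q}c_{pq}\,\chi^i_{\alpha_p}\otimes\chi^i_{\alpha_q}\Big)\otimes\cdots\otimes\chi^k_{\beta_k},$$
where the bracket replaces the factor $\chi^i_{\beta_i}$. We write $g_i(\beta;\alpha_1,\dots,\alpha_m)$ when the remaining entries of $\alpha$ equal $\omega_i$. By Lemma \ref{hilb}, if $\alpha_1=\dots=\alpha_m=\beta_i$ then
\begin{equation}\label{parity}
g_i(\beta;\alpha_1,\dots,\alpha_m)=\begin{cases}g_i(\beta)&\text{if $m$ is odd,}\\ g_{i-1}(\beta)&\text{if $m$ is even.}\end{cases}
\end{equation}

Let $D$ be the set of all the $g_i(\beta;\alpha)$, and let $L=\delta D$. Both sets are continuous images of a scattered compact space, so they are compact and scattered. By Lemma \ref{hilb}, the members of $D$ have completely bounded norm at most $C_k=2^{k+1}(k+5)$. So those of $L$ have completely bounded norm at most $(n+1)C_k$. Since $N$ is arbitrary, the next result verifies the hypothesis of Proposition \ref{reduce}, and proves part (1).

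\begin{proposition}\label{nosec}
Every section $S$ over $L$ satisfies
$$k!\,(\|S\|+C_k)\geq\frac{\log N}{2k}.$$
\end{proposition}

\begin{proof}
We may assume that $\|S\|<\infty$. Make $C(D)$ a symmetric $C(Z)$-module by letting $a$ act as the scalar $a(o)$. Then
$$h(a_1,\dots,a_{k+1})(g)=\big(S(\delta g)-g\big)(a_1,\dots,a_{k+1})\qquad(g\in D)$$
defines a cocycle with values in $C(D)$. Using Lemma \ref{desc}, put $\phi_g=h^\flat(\cdot,\dots,\cdot)(g)$. This $k$-linear form depends continuously on $g$, and $\|\phi_g\|\leq k!(\|S\|+C_k)$. For $\gamma\in\Gamma$ put
$$R(g;\gamma)=\phi_g(e^1_{\gamma_1},\dots,e^k_{\gamma_k}).$$

An increasing sequence of projections is weakly Cauchy. So by Lemmas \ref{schur} and \ref{tail}, for each $g$ and $j$ there is an ordinal $\xi_j(g)<\omega_j$ with the following property: the form obtained by inserting $e^j_\xi$ in the $j$th place of $\phi_g$ is the same for all $\xi\in[\xi_j(g),\omega_j)$. We extend $R(g;\cdot)$ from $\Gamma$ to $Z$, by replacing each coordinate equal to $\omega_j$ with any such $\xi$. This amounts to inserting the lower semicontinuous projection $\sup_\xi e^j_\xi$ of $C(Z)^{**}$. Put $T(g)=R(g;o)$. We need two continuity properties of the extended function.

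\smallskip
(i) \emph{$T$ is sequentially continuous on $D$.} Indeed, countably many ordinals below $\omega_j$ have an upper bound below $\omega_j$. So on any countable subset of $D$, the function $T$ agrees with the continuous function $R(\cdot\,;\gamma)$ for a single $\gamma\in\Gamma$.

\smallskip
(ii) \emph{Fix $i$, $\beta$, $\alpha_1,\dots,\alpha_m$, and $\xi<\omega_i$. For $\alpha'\in[0,\omega_i]^{N-m}$ write $g(\alpha')=g_i(\beta;\alpha_1,\dots,\alpha_m,\alpha')$. Then $R(g(\alpha');o[i,\xi])$ is constant for $\alpha'$ in a neighborhood of the point $w=(\omega_i,\dots,\omega_i)$.}

To see this, note that there are at most $\aleph_i$ cochains $g(\alpha')$. So for each $j>i$ we may fix $\gamma_j<\omega_j$ which exceeds every $\xi_j(g(\alpha'))$. Put $\gamma_i=\xi$. Any intersection of fewer than $\aleph_i$ neighborhoods of $w$ is a neighborhood of $w$. In particular, each continuous scalar function of $\alpha'$ is constant near $w$. There are fewer than $\aleph_i$ ways to complete $\gamma_i,\dots,\gamma_k$ to a point $\gamma\in\Gamma$. Hence there is one neighborhood of $w$ on which $R(g(\alpha');\gamma)=R(g(w);\gamma)$ for all these $\gamma$. Given $\alpha'$ in this neighborhood, take $\gamma_j$ larger than $\xi_j(g(\alpha'))$ and $\xi_j(g(w))$ for each $j<i$. This gives (ii).

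\smallskip
By (i) and Lemma \ref{tail}, each of the finitely many functions
$$(\beta,\alpha_1,\dots,\alpha_m)\mapsto T(g_i(\beta;\alpha_1,\dots,\alpha_m))\qquad\text{on }\Gamma\times[0,\omega_i)^m$$
is constant once all its variables are large enough. Fix a sufficiently large $\beta\in\Gamma$, and put $z_i=T(g_i(\beta))$ for $0\leq i\leq k$. Then by \eqref{parity}, for all $i\geq1$ and all $\alpha_1,\dots,\alpha_m\in[\beta_i,\omega_i)$,
\begin{equation}\label{alt}
T(g_i(\beta;\alpha_1,\dots,\alpha_m))=\begin{cases}z_i&\text{if $m$ is odd,}\\ z_{i-1}&\text{if $m$ is even.}\end{cases}
\end{equation}

By \eqref{ends}, the cochains $g_0(\beta)$ and $g_k(\beta)$ have the same coboundary, namely $0$. So if we compose $h$ with the module map $C(D)\to\C_o$ given by $v\mapsto v(g_0(\beta))-v(g_k(\beta))$, the terms containing $S$ cancel, and we are left with $g_k(\beta)$. Parts (b) and (c) of Lemma \ref{desc} now give
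$$\phi_{g_0(\beta)}-\phi_{g_k(\beta)}=\varepsilon\,\Alt(\chi^1_{\beta_1}\otimes\cdots\otimes\chi^k_{\beta_k}).$$
Evaluating at $(e^1_{\gamma_1},\dots,e^k_{\gamma_k})$ for large $\gamma$, we find that $z_0-z_k=\varepsilon$. Fix an index $i$ with $|z_i-z_{i-1}|\geq\varepsilon/k$.

We now choose ordinals $\alpha_1,\zeta_1,\alpha_2,\zeta_2,\dots,\alpha_N,\zeta_N$ in $[\beta_i,\omega_i)$, in this order. When $\alpha_1,\dots,\alpha_m$ have been chosen, put $g^m=g_i(\beta;\alpha_1,\dots,\alpha_m)$, and take $\zeta_m$ larger than $\xi_i(g^m)$ and than the earlier $\zeta$'s. Then require all the later $\alpha$'s to be so large that (ii) applies with $\xi=\zeta_m$. For the final cochain $g=g^N$ we obtain
$$R(g;o[i,\zeta_m])=R(g^m;o[i,\zeta_m])=T(g^m)\qquad(1\leq m\leq N).$$
The left side equals $\psi(e^i_{\zeta_m})$, where $\psi$ is the linear functional obtained from $\phi_g$ by inserting $e^j_{\xi_j(g)}$ in each place $j\neq i$. By \eqref{alt} these numbers are alternately $z_i$ and $z_{i-1}$. The projections $e^i_{\zeta_{m+1}}-e^i_{\zeta_m}$ are mutually orthogonal, and so
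$$k!\,(\|S\|+C_k)\geq\|\psi\|\geq(N-1)\frac{\varepsilon}{k}\geq\frac{\log N}{2k}.\qedhere$$
\end{proof}

We turn to part (2), and again start with a reduction. Let $K$ be any compact Hausdorff space. Put
$$\partial=\sum_{i=1}^k(-1)^i\Delta_i:W_{k+1}(K)\to W_k(K),\qquad X=\ker\partial .$$
Then $X$ is a symmetric Banach module.

\begin{lemma}\label{sig}
If $\HH^n(\A,X)=0$, then there is a bounded $k$-linear map $\sigma:\A^k\to W_{k+1}(K)$ such that
$$\partial\sigma(a_1,\dots,a_k)(t;x_1,\dots,x_k)=\det[\,a_p(x_q)-a_p(t)\,]_{p,q}.$$
\end{lemma}

\begin{proof}
Define a $p$-cochain $w_p$ with values in $W_p(K)$ by
$$w_p(a_1,\dots,a_p)(t;x_1,\dots,x_p)=\prod_{i=1}^p(a_i(x_i)-a_i(t)).$$
Equation \eqref{leib} says that $\delta w_k=\partial w_{k+1}$. Hence $\partial\delta w_{k+1}=\delta\delta w_k=0$, so that the $n$-cocycle $\delta w_{k+1}$ has values in $X$. Let $g$ be a primitive of it with values in $X$. Then $f=w_{k+1}-g$ is a cocycle with values in $W_{k+1}(K)$, and $\partial f=\delta w_k$. By Lemma \ref{desc}, the map $\sigma=f^\flat$ satisfies $\partial\sigma=\Alt w_k$, as required.
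\end{proof}

Suppose from now on that $K$ has infinite height and that such a $\sigma$ exists. We shall reach a contradiction. Put $C=\|\sigma\|$. For $t\in\Omega^k$ we write $t^1,\dots,t^k\in\Omega$ for the components of $t$.

\begin{lemma}\label{cube}
For every $J$, with $\Omega=\{-1,1\}^J$, there is a $k$-linear map $\tau:C(\Omega)^k\to W_{k+1}(\Omega^k)$ of norm at most $C$ such that
\begin{enumerate}
\item[(a)] $\partial\tau(a_1,\dots,a_k)(t;x_1,\dots,x_k)=\det[\,a_p(x_q^p)-a_p(t^p)\,]_{p,q}$;
\item[(b)] $\tau(r_{j_1},\dots,r_{j_k})$ depends only on the first $\max_ij_i$ coordinates of each component of each of its variables.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\eta>0$. For each word $v$ of length $j\leq J$ in the alphabet $\{-1,1\}^k$ we choose a point $y_v\in K^{(J-j)}$ and an open neighborhood $O_v$ of it. We begin with any point of $K^{(J)}$, and with $O_\emptyset=K$.

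Suppose that this has been done for the words of length $j-1$, with disjoint neighborhoods. Each of these neighborhoods contains infinitely many points of $K^{(J-j)}$. Assign $2^k$ distinct ones to the successors of the corresponding word. Choose continuous functions $b^1_j,\dots,b^k_j:K\to[-1,1]$ such that, for each $v$ of length $j$, the tuple $(b^1_j,\dots,b^k_j)$ equals the last letter of $v$ near $y_v$. Then choose disjoint neighborhoods $O_v$ on which this holds, each contained in the neighborhood of its predecessor. Take them so small that each function $\sigma(b^1_{j_1},\dots,b^k_{j_k})$ with $\max_ij_i=j$ oscillates by at most $\eta$ on each product of $k+2$ of them.

Identify $\Omega^k$ with the set of points $y_v$, for $v$ of length $J$, in such a way that $b^i_j(t)=r_j(t^i)$. Each $a\in C(\Omega)$ extends uniquely to a polynomial on $[-1,1]^J$ which is affine in each variable, and the extension has the same supremum norm. So $\iota_i(a)=a(b^i_1,\dots,b^i_J)$ defines a linear contraction $\iota_i:C(\Omega)\to\A$. Let $\tau_\eta(a_1,\dots,a_k)$ be the restriction of $\sigma(\iota_1a_1,\dots,\iota_ka_k)$ to $(\Omega^k)^{k+2}$. Then $\tau_\eta$ has norm at most $C$, satisfies (a), and satisfies (b) up to a pointwise error $\eta$. These maps lie in a fixed finite dimensional space, and we let $\tau$ be a cluster point as $\eta\to0$.
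\end{proof}

Fix integers $N\geq2$ and $M\geq3$, and a number $\kappa>0$. Let $J$ be a multiple of $N^N$. The number $J/N^N$ of blocks will be taken large in terms of $k,C,M$ and $\kappa$. Let $\tau$ be as in Lemma \ref{cube}.

Given pairs $m_i<j_i$ for $1\leq i\leq k$, we define a contractive functional $\Theta$ on $V_k(\Omega^k)$. Choose $t\in\Omega^k$ at random. For each $i$, obtain $x_i$ from $t$ by replacing the coordinates of $t^i$ after the $m_i$th with new independent random signs. Put
$$\Theta(F)=\E\Big[F(t;x_1,\dots,x_k)\prod_{i=1}^kr_{j_i}(x_i^i)\Big].$$
Write $P^i_m$ and $r^i_j$ for $P_m$ and $r_j$ in the $i$th component. Then
\begin{equation}\label{theta}
\Theta(a_0\otimes\cdots\otimes a_k)=\int_{\Omega^k}a_0\prod_{i=1}^kP^i_{m_i}(r^i_{j_i}a_i).
\end{equation}
Now let $B_1,\dots,B_k$ be distinct blocks. Draw their random triples $(m_i,l_i,j_i)$ independently, form $\Theta$, and put
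$$\lambda_i(B_1,\dots,B_k)=(-1)^i\,\E\;\Theta\big(\Delta_i\tau(r_{j_1},\dots,r_{j_k})\big).$$
Clearly $|\lambda_i|\leq C$. We establish three facts about these numbers.

First, $x_q^p=t^p$ for $p\neq q$, so the matrix in Lemma \ref{cube}(a) is diagonal at the points used by $\Theta$. Since $j_i>m_i$, it follows that
\begin{equation}\label{sum}
\sum_{i=1}^k\lambda_i(B_1,\dots,B_k)=\E\prod_{i=1}^k\big(1-r_{j_i}(t^i)\,r_{j_i}(x^i_i)\big)=1 .
\end{equation}

Second,
\begin{equation}\label{last}
|\lambda_i(B_1,\dots,B_k)|\leq10C/\sqrt N\qquad\text{if $B_i$ comes after all the other $B_p$.}
\end{equation}
To prove this, fix the triples, and the values of $t^p$ and $x^p_p$, for all $p\neq i$. Then $t$, and each $x_p$ with $p\neq i$, is a function of $t^i$ alone. For $y\in\Omega$, let $t[y]$ be $t$ with its $i$th component changed to $y$. Define $\rho(a)(t^i;y,y')$ to be the value of $\tau(r_{j_1},\dots,a,\dots,r_{j_k})$, with $a$ in the $i$th place, at
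$$(t;x_1,\dots,x_{i-1},t[y],t[y'],x_{i+1},\dots,x_k).$$
Then $\rho$ maps $C(\Omega)$ into $W_2(\Omega)$, and $\|\rho\|\leq C$. By Lemma \ref{cube}(b) and the position of $B_i$, it satisfies the hypothesis of Lemma \ref{block} for the block $B_i$. Up to a sign, the average over the remaining random choices in the definition of $\lambda_i$ is $\E\,\theta_{m_i,j_i}(\Delta_1\rho(r_{j_i}))$. So Lemma \ref{block} gives \eqref{last}.

Third, fix $i$, two places $p\neq q$, and the blocks in the other places. Let $B^1,\dots,B^M,\bar B^1,\dots,\bar B^M$ be further distinct blocks. Write $\lambda(u,v)$ for the value of $\lambda_i$ with $B^u$ in place $p$ and $\bar B^v$ in place $q$. Then
\begin{equation}\label{stable}
\Big|\sum_{u\neq v}\frac{\lambda(u,v)}{u-v}\Big|\leq16\,CM .
\end{equation}
It suffices to prove the corresponding inequality with a triple fixed for each block involved. Write $m_u<j_u$ and $\bar m_v<\bar j_v$ for the pairs coming from $B^u$ and $\bar B^v$, and $\Theta_{uv}$ for the resulting functional. For $m<j$ we have $P^p_m(r^p_ja)=P^p_m(r^p_j(P^p_j-P^p_{j-1})a)$. The $j_u$ are distinct, and so
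$$\sum_u\|P^p_{m_u}(r^p_{j_u}a)\|_2^2\leq\|a\|_2^2\qquad(a\in C(\Omega^k)).$$
The same holds in place $q$. Apply Hilbert's inequality under the integral in \eqref{theta}, and then the Cauchy--Schwarz inequality. This shows that for all signs $\epsilon_u,\bar\epsilon_v$, the functional
$$\Theta_{\epsilon,\bar\epsilon}=\sum_{u\neq v}\frac{\epsilon_u\bar\epsilon_v}{u-v}\,\Theta_{uv}$$
has norm at most $4$. Take $a_\epsilon$ and $\bar a_{\bar\epsilon}$ as in \eqref{riesz}, for the indices $j_u$ and $\bar j_v$ respectively. Displaying only the places $p$ and $q$ of $\tau$, we have
$$\sum_{u\neq v}\frac{\Theta_{uv}(\Delta_i\tau(r_{j_u},r_{\bar j_v}))}{u-v}=\E_{\epsilon,\bar\epsilon}\,\Theta_{\epsilon,\bar\epsilon}\big(\Delta_i\tau(a_\epsilon,\bar a_{\bar\epsilon})\big).$$
The right side has modulus at most $4C(2\sqrt M)^2$, which proves \eqref{stable}.

We can now finish. If the number of blocks is large enough, Ramsey's theorem gives a set $\mathcal R$ of $2M+k$ blocks with the following property. For each $i$, and all distinct $B_1,\dots,B_k\in\mathcal R$, the number $\lambda_i(B_1,\dots,B_k)$ is within $\kappa$ of a number $\lambda_i^\nu$ which depends only on $i$ and on the relative order $\nu$ of $B_1,\dots,B_k$.

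Suppose that the orders $\nu$ and $\nu'$ differ by the interchange of two neighbors $B_p$ and $B_q$. Choose $2M$ consecutive members $B^1<\bar B^1<\dots<B^M<\bar B^M$ of $\mathcal R$, and place the other $k-2$ blocks in $\mathcal R$ before and after them as $\nu$ prescribes. Then $\lambda(u,v)$ is within $\kappa$ of one of $\lambda_i^\nu,\lambda_i^{\nu'}$ when $u<v$, and within $\kappa$ of the other when $u>v$. Since $\sum_{u<v}1/(v-u)\geq M(\log M-1)$, it follows from \eqref{stable} that
$$|\lambda_i^\nu-\lambda_i^{\nu'}|\leq2\kappa+\frac{16C}{\log M-1}.$$
Fewer than $k$ such interchanges bring $B_i$ to the last position, where \eqref{last} applies. Therefore \eqref{sum} yields
$$1\leq k\Big(2\kappa+\frac{10C}{\sqrt N}\Big)+k^2\Big(2\kappa+\frac{16C}{\log M-1}\Big).$$
This is false when $\kappa$ is small and $M,N$ are large. So no map $\sigma$ as in Lemma \ref{sig} exists, and $\HH^n(C(K),X)\neq0$. This proves part (2), and with it Theorem \ref{main}.

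\medskip
\noindent{\bf Attributions and addenda:} Besides the themes shared with \cite{B} and the debts to \cite{J1} and \cite{He1} noted above, several of our devices are classical. The passage between $C(K)$-valued operators and weak* continuous selections in Proposition \ref{reduce} is familiar from Zippin's work on extension of operators \cite{Z}. Both uses of Hilbert's inequality are forms of the unboundedness of the main triangle projection \cite{KP}. Lemma \ref{schur} is of a type due to Pe\l czy\'nski, and the product in \eqref{riesz} is that of Salem and Zygmund. The use of one further cardinal for each further degree is standard in homological algebra.

We do not know whether $\HH^4(C(K),C(K))$ can be nonzero for a space of weight $\aleph_1$. Nor do we have a description of the nonmetrizable spaces for which all the groups $\HH^n(C(K),C(K))$, $n\geq1$, vanish.

\end{document}
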